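\documentclass[11pt]{amsart}
\usepackage{amssymb,esint}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title[Widely degenerate orthotropic problems]{Sharp Lipschitz regularity and gradient continuity\\ for widely degenerate orthotropic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study local minimizers of
\[
\sum_{i=1}^N\frac1p\int(|u_{x_i}|-\delta_i)_+^p\,dx+\int f\,u\,dx
\]
for all $N\ge2$, $1<p<\infty$ and $\delta_i\ge0$. They are locally Lipschitz if $f$ belongs to an explicit Lorentz space $L^{N,s}$, and no weaker condition on the distribution function of $f$ is sufficient. In particular, $f\in L^q$ with $q>N$ is always enough, while $f\in L^{N,1}$ in general is not. When $p\ge2$ and the $\delta_i$ vanish, local minimizers are $C^1$ under the same assumption, and $C^{1,\alpha}$ if $f\in L^q$ with $q>N$. This too holds in every dimension.
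\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The subject of this paper is the gradient regularity of local minimizers of
\[
\mathfrak F(u;\Omega')=\sum_{i=1}^N\int_{\Omega'}\frac{(|u_{x_i}|-\delta_i)_+^p}{p}\,dx+\int_{\Omega'}f\,u\,dx,\qquad u\in W^{1,p}_{loc}(\Omega),\ \Omega'\Subset\Omega.
\]
Here $\Omega\subset\mathbb R^N$ is open, $N\ge2$, $1<p<\infty$, $\delta_i\ge0$ and $f\in L^N_{loc}(\Omega)$. When all the $\delta_i$ vanish, the Euler--Lagrange equation is the {\it orthotropic $p$-Laplace equation}
\begin{equation}\label{ortho}
\sum_{i=1}^N\big(|u_{x_i}|^{p-2}u_{x_i}\big)_{x_i}=f.
\end{equation}
If $p>2$ or some $\delta_i$ is positive, ellipticity is lost on an {\it unbounded} set of gradients, so the theory of the $p$-Laplacian does not apply.

After the early work \cite{UU}, Bousquet, Brasco and Julin \cite{BBJ} obtained Lipschitz continuity in two cases: $N=2$, $p\ge2$, $f\in W^{1,p'}_{loc}$, and $N\ge2$, $p\ge4$, $f\in W^{1,\infty}_{loc}$. They conjectured that $f\in L^q_{loc}$ with $q>N$ should suffice. Bousquet, Brasco, Leone and Verde \cite{BBLV} covered all $N\ge 2$ and $p\ge2$, for $f\in W^{1,h}_{loc}$ with $h>N/2$. They left open the case where $1<p<2$ and some $\delta_i$ is positive. Demengel \cite{De} treated \eqref{ortho} with bounded $f$, and integrands of Orlicz growth are studied in \cite{LOS}. For the standard $p$-Laplacian the sharp assumption is $f\in L^{N,1}_{loc}$, see \cite{DM,KM}.

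To our knowledge, continuity of the gradient for \eqref{ortho} has been established only in the plane. For $f=0$, Bousquet and Brasco \cite{BB2} proved $C^1$ regularity, and a modulus of continuity was found in \cite{LR}. For $p>2$, H\"older continuity of the gradient is the object of the recent preprints \cite{Pl} and \cite{Ka}, the latter with the optimal exponent. The case $N\ge3$ is listed as an open problem in \cite{BBLV}. Strict convexity alone cannot settle it, in view of Mooney's counterexample \cite{Mo}.

\subsection{Main results}
We use the Lorentz quasi-norm
\[
\|f\|_{L^{N,s}(E)}=\left(\int_0^\infty\lambda^s\,\big|\{x\in E:|f(x)|>\lambda\}\big|^{\frac sN}\,\frac{d\lambda}{\lambda}\right)^{\frac1s}.
\]
On bounded sets, $L^q\subset L^{N,s}\subset L^{N,1}\subset L^N$ whenever $q>N$ and $0<s\le1$. Throughout the paper, $s$ is defined by
\begin{equation}\label{s}
\frac1s=1+\frac1N\,\max_{1\le j\le N}\sum_{i\ne j}\theta_i,\qquad
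\theta_i=\begin{cases}1,&\text{if }\delta_i>0,\\ (1-2/p)_+,&\text{if }\delta_i=0.\end{cases}
\end{equation}
Thus $s=N/(2N-1)$ if all the $\delta_i$ are positive, and
\[
s=\frac{Np}{Np+(N-1)(p-2)}\qquad\text{for equation \eqref{ortho} with }p\ge2.
\]
We also set $\delta=\max_i\delta_i$.

\begin{teoA}[Lipschitz regularity]
Let $N\ge2$, $1<p<\infty$ and $f\in L^{N,s}_{loc}(\Omega)$. Every local minimizer $U$ of $\mathfrak F$ is locally Lipschitz. For every ball $B_R\Subset\Omega$,
\begin{equation}\label{lip}
\|\nabla U\|_{L^\infty(B_{R/2})}\le C(N,p)\left[\Big(\fint_{B_R}|\nabla U|^p\,dx\Big)^{\frac1p}+\|f\|_{L^{N,s}(B_R)}^{\frac1{p-1}}+\delta\right].
\end{equation}
\end{teoA}

This proves the conjecture of \cite{BBJ}. The next result shows that the assumption on $f$ is the best possible one among those invariant under rearrangement.

\begin{teoB}[Sharpness]
Let $N\ge2$, $1<p<\infty$, and let $h\in L^N\setminus L^{N,s}$ on a cube. There exist a function $f$ on $\mathbb R^N$ with
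\[
|\{|f|>\lambda\}|\le|\{|h|>\lambda\}|\qquad\text{for every }\lambda>0,
\]
and a local minimizer of $\mathfrak F$ in $\mathbb R^N$ whose gradient is unbounded in every neighborhood of the origin.
\end{teoB}

Since $s<1$ as soon as $p>2$ or $\delta>0$, in all these cases $f\in L^{N,1}$ does {\it not} imply Lipschitz continuity.

\begin{teoC}[Continuity of the gradient]
Let $N\ge2$, $p\ge2$ and $\delta=0$, and let $U$ be a local minimizer of $\mathfrak F$. If $f\in L^{N,s}_{loc}(\Omega)$, then $U\in C^1(\Omega)$. If $f\in L^q_{loc}(\Omega)$ with $q>N$, then $U\in C^{1,\alpha}_{loc}(\Omega)$ for some $\alpha=\alpha(N,p,q)>0$.
\end{teoC}

The exponent $\alpha$ comes from a compactness argument and is not explicit. We prove nothing about continuity of the gradient for $p<2$, nor about continuity of $(|U_{x_i}|-\delta_i)_+$ for $\delta>0$.

We now describe the proofs. The equation is never differentiated. We double {\it one} coordinate, and compare $u(x+te_1)-u(x)$ with a concave function of $t$. Doubling of variables for gradient bounds goes back to Kruzhkov \cite{Kr} and Ishii and Lions \cite{IL}, and its viscosity version is the tool of \cite{De}. Here the orthotropic structure yields an inequality in divergence form, in $N+1$ variables, to which De Giorgi's truncations apply. The concavity absorbs the part of $f$ below a level $\lambda$, and we iterate over dyadic levels. The outcome is Proposition \ref{prop:slope}, on which Theorems A and C both rest.

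Theorem C is reduced to a Liouville theorem for entire Lipschitz solutions. We find a segment on which a blow-down has maximal slope, extend it to a line, and conclude by induction on the dimension. The role of this line recalls the blow-up analysis of infinity harmonic functions in \cite{CEG}. The extension uses Bony's scheme for the propagation of maxima \cite{Bo}, together with the classical devices of Hopf barriers, Moser's negative powers and Agmon's exponential weights.

\subsection{Plan of the paper}
Section \ref{sec:prel} introduces normalized solutions and an approximation scheme. Section \ref{sec:energy} contains the estimates in doubled variables. Theorems A, B and C are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}. Two elementary inequalities are placed in an appendix.

\section{Preliminaries}\label{sec:prel}

\subsection{Definitions and basic results}
We write $Q_r=(-r,r)^N$ and $g_i(t)=(|t|-\delta_i)_+^p/p$. Inequalities, suprema and oscillations involving derivatives are understood up to null sets. A {\it local minimizer} is a function $U\in W^{1,p}_{loc}(\Omega)$ with $\mathfrak F(U;\Omega')\le\mathfrak F(U+\varphi;\Omega')$ for all $\Omega'\Subset\Omega$ and $\varphi\in W^{1,p}_0(\Omega')$. By convexity, this is the same as being a weak solution of $\sum_i(g_i'(U_{x_i}))_{x_i}=f$.

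Let $A_1,\dots,A_N:[-1,1]\to[-1,1]$ be continuous and nondecreasing. A {\it normalized solution} is a Lipschitz function $u$ which satisfies, in the weak sense,
\[
\sum_{i=1}^N\big(A_i(u_{x_i})\big)_{x_i}=f,\qquad |u_{x_i}|\le1\quad(i=1,\dots,N).
\]
The rescaled function $u(\bar x+\rho x)/\rho$ is again a normalized solution. Its source $\rho f(\bar x+\rho x)$ has the same $L^{N,s}$ quasi-norm as $f$, on corresponding sets.

Given $0<\nu\le1$ and an interval $J\subset[-1,1]$, we consider two structure conditions:
\begin{align}
(A_i(a)-A_i(b))(a-b)&\ge\nu\,|a-b|^{\frac2{1-\theta_i}},&&a,b\in[-1,1],\ \text{whenever }\theta_i<1,\label{H1}\\
(A_1(a)-A_1(b))(a-b)&\ge\nu\,|a-b|^2,&&a\in[-1,1],\ b\in J.\label{H2}
\end{align}

We need the following particular case of \cite[Main Theorem]{BB1}. Recall that smooth boundary data on a ball satisfy the bounded slope condition.

\begin{teo}[\cite{BB1}]\label{teo:BB}
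Let $B$ be a ball, $\varphi\in C^\infty_0(\mathbb R^N)$ and $f\in L^\infty(B)$. Let $F:\mathbb R^N\to\mathbb R$ be such that $F(z)-\mu|z|^2$ is convex for some $\mu>0$. Then $\int_B[F(\nabla v)+fv]\,dx$ has a minimizer in $\varphi+W^{1,1}_0(B)$, and this minimizer is Lipschitz in $B$.
\end{teo}

\subsection{Approximation scheme}
We adapt \cite[Section 2]{BBJ}. Fix a local minimizer $U$ and a ball $B\Subset\Omega$. Take $U_n\in C_0^\infty(\mathbb R^N)$ converging to $U$ in $W^{1,p}(B)$, and then $\varepsilon_n\downarrow0$ with $\varepsilon_n\int_B|\nabla U_n|^2\to0$. Put $f_n=f\,1_{\{|f|\le n\}}$. By Theorem \ref{teo:BB}, the functional
\[
\mathfrak F_n(v)=\int_B\Big[\sum_{i=1}^Ng_i(v_{x_i})+\frac{\varepsilon_n}2|\nabla v|^2+f_nv\Big]dx
\]
has a Lipschitz minimizer $u_n$ in $U_n+W^{1,1}_0(B)$.

\begin{lm}[Convergence to a minimizer]\label{lm:conv}
We have
\[
\limsup_{n\to\infty}\fint_B|\nabla u_n|^p\le C(N,p)\Big[\fint_B|\nabla U|^p+\|f\|_{L^N(B)}^{p'}+\delta^p\Big].
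\]
A subsequence of $u_n$ converges weakly in $W^{1,p}(B)$ to a function $\widetilde u$ such that $|\widetilde u_{x_i}-U_{x_i}|\le2\delta_i$ for every $i$.
\end{lm}

\begin{proof}
The Sobolev inequality in $W^{1,1}_0$ gives
\[
\Big|\int_Bf_n(u_n-U_n)\Big|\le C\,\|f\|_{L^N(B)}\,|B|^{1/p'}\,\|\nabla u_n-\nabla U_n\|_{L^p(B)}.
\]
The energy bound follows from this, from $\mathfrak F_n(u_n)\le\mathfrak F_n(U_n)$, from $|t|^p\le2^{p-1}(p\,g_i(t)+\delta^p)$ and from Young's inequality.

A subsequence thus converges to some $\widetilde u\in U+W^{1,p}_0(B)$, weakly in $W^{1,p}(B)$ and strongly in $L^{N/(N-1)}(B)$. By lower semicontinuity, $\mathfrak F(\widetilde u;B)\le\lim\mathfrak F_n(U_n)=\mathfrak F(U;B)$. Hence $\widetilde u$, $U$ and their average are all minimizers. It follows that $g_i$ is affine between $\widetilde u_{x_i}(x)$ and $U_{x_i}(x)$ for a.e.\ $x$. These two numbers are then equal, or both lie in $[-\delta_i,\delta_i]$.
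\end{proof}

\section{Local energy estimates in doubled variables}\label{sec:energy}

In this section $u$ is a normalized solution in $Q_1$, with $f\in L^{N,s}(Q_1)$, and \eqref{H1}, \eqref{H2} hold. Constants depend only on $N$, $p$ and $\nu$. In particular, they do not depend on $J$.

\subsection{The basic inequality}
For $X=(X_0,\dots,X_N)\in\mathbb R^{N+1}$ we set
\[
x=(X_1,X_2,\dots,X_N),\qquad y=(X_0,X_2,\dots,X_N),\qquad t=X_1-X_0,
\]
so that $x=y+te_1$. Let $R\le1$ and $T>0$, and let $\omega\in C^2([0,T])$ be concave, with $\omega'$ taking values in $J$. On
\[
D=\{X\in(-R,R)^{N+1}:0<t<T\}
\]
we define $\Phi(X)=u(x)-u(y)-\omega(t)$, and a vector field $\mathcal B$ by
\begin{gather*}
\mathcal B_0=A_1(\omega'(t))-A_1(u_{x_1}(y)),\qquad \mathcal B_1=A_1(u_{x_1}(x))-A_1(\omega'(t)),\\
\mathcal B_i=A_i(u_{x_i}(x))-A_i(u_{x_i}(y)),\qquad i=2,\dots,N.
\end{gather*}
Each $\mathcal B_j$ has the form $A(a)-A(b)$, where $A$ is one of the $A_i$ and $a-b=\Phi_{X_j}$. In particular $|\mathcal B_j|\le2$ and $\mathcal B_j\Phi_{X_j}\ge0$.

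\begin{lm}\label{lm:double}
For every Lipschitz function $\varphi\ge0$ vanishing on $\partial D$,
\begin{equation}\label{double}
\int_D\langle\mathcal B,\nabla\varphi\rangle\,dX+2\nu\int_D|\omega''(t)|\,\varphi\,dX\le\int_D(f(y)-f(x))\,\varphi\,dX.
\end{equation}
\end{lm}

\begin{proof}
Extend $\varphi$ by zero. Test the equation in the variable $x$ with $\varphi$, for fixed $X_0$, and integrate in $X_0$. Do the same in the variable $y$, for fixed $X_1$, and subtract. This gives
\[
\int_D\langle\mathcal B,\nabla\varphi\rangle+\int_DA_1(\omega'(t))\,(\varphi_{X_1}-\varphi_{X_0})=\int_D(f(y)-f(x))\,\varphi.
\]
In the coordinates $t$, $X_0+X_1$, $X_2,\dots,X_N$ we have $\varphi_{X_1}-\varphi_{X_0}=2\varphi_t$. By \eqref{H2}, the function $A_1(\omega')-\nu\omega'$ is nonincreasing in $t$. The second integral is therefore at least $2\nu\int\omega'\varphi_t=2\nu\int|\omega''|\varphi$.
\end{proof}

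\subsection{A slope estimate}
We say that property $\mathcal P(R,L,d)$ holds if
\[
u(x+te_1)-u(x)\le Lt+d\qquad\text{whenever }t\ge0\text{ and }x,\,x+te_1\in Q_R.
\]
The next lemma reduces the error $d$, at the price of a small increase of the slope $L$. In this subsection we set
\[
q=N-\frac14,\qquad K=\frac2\nu,\qquad f_\lambda=|f|\,1_{\{|f|>\lambda\}},\qquad H(\lambda)=\Big(\lambda^{N-q}\int_{Q_1}f_\lambda^q\,dx\Big)^{\frac1N}.
\]

\begin{lm}\label{lm:step}
There is a constant $\Lambda\ge100$ with the following property. Let $1/2\le R\le1$ and
\[
\lambda\ge\Lambda,\qquad\max\{\lambda^{-1/2},\Lambda H(\lambda)^s\}\le\varepsilon\le1,\qquad[L,L+K\varepsilon]\subset J,\qquad d=\varepsilon^2/\lambda.
\]
Then $\mathcal P(R,L,d)$ implies $\mathcal P(R-\lambda^{-1/2},L+K\varepsilon,d/4)$.
\end{lm}

\begin{proof}
{\it Choice of the test function.} Put $\sigma=\lambda^{-1/2}$, $T=\varepsilon/\lambda$ and
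\[
\omega(t)=(L+K\varepsilon)\,t-\frac{K\lambda}2\,t^2,\qquad\psi(X)=\frac d\sigma\Big(\max_j|X_j|-R+\sigma\Big)_+.
\]
On $[0,T]$ we have $\omega'\in J$ and $\omega(t)\ge Lt$. Moreover $\omega(T)=LT+Kd/2\ge LT+d$, and $\sum_j|\psi_{X_j}|\le d/\sigma=\varepsilon^2\sigma$. By $\mathcal P(R,L,d)$, the function $\phi=(\Phi-\psi)_+/d$ takes values in $[0,1]$ and vanishes on $\partial D$. We extend it by zero.

It suffices to prove that $\phi\le1/4$. Indeed, this gives the conclusion for $t\le T$, while for $t\ge T$ we have $Lt+d\le(L+\varepsilon)t$.

We insert $\varphi=d\,(\phi-k)_+$, $k\ge0$, in \eqref{double}. Since $2\nu|\omega''|=4\lambda$, $|f|\le\lambda+f_\lambda$ and $\lambda d=\varepsilon^2$, we obtain
\begin{equation}\label{level}
\frac1{\varepsilon^2}\int_{\{\phi>k\}}\langle\mathcal B,\nabla\Phi\rangle+2\int(\phi-k)_+\le\int G\,(\phi-k)_++2\sigma\,|\{\phi>k\}|,
\end{equation}
where $G=(f_\lambda(x)+f_\lambda(y))\,1_D/\lambda$.

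\smallskip\noindent{\it Change of scale.} Let $\vartheta_0=\vartheta_1=0$ and $\vartheta_j=\theta_j$ for $j\ge2$. We pass to the variables $\widehat X_j=X_j/(T\varepsilon^{\vartheta_j})$. As $T/d=1/\varepsilon$,
\[
|\phi_{\widehat X_j}|\le\varepsilon^{\vartheta_j-1}|\Phi_{X_j}|+1.
\]
If $\vartheta_j=1$, the right-hand side is at most $3$. If $\vartheta_j<1$, then \eqref{H1} or \eqref{H2} gives
\[
\big(\varepsilon^{\vartheta_j-1}|\Phi_{X_j}|\big)^2\le1+\varepsilon^{-2}|\Phi_{X_j}|^{\frac2{1-\vartheta_j}}\le1+\frac{\mathcal B_j\Phi_{X_j}}{\nu\,\varepsilon^2}.
\]
From now on, measures, integrals and gradients refer to the new variables. Set $m(k)=|\{\phi>k\}|$ and $Y(k)=\int(\phi-k)_+$. Then \eqref{level} yields
\begin{align}
2Y(k)&\le\int G\,(\phi-k)_++2\sigma\,m(k),\label{i}\\
\int|\nabla(\phi-k)_+|^2&\le C\int G\,(\phi-k)_++C\,m(k).\label{ii}
\end{align}
By \eqref{s}, the Jacobian $\prod_jT\varepsilon^{\vartheta_j}$ is at least $T\lambda^{-N}\varepsilon^{N/s}$. For fixed $x$ (or $y$), the remaining variable of $D$ ranges in an interval of length at most $T$. Since $1\le1/s\le2$, it follows that
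\[
\int G^q\le2^qH(\lambda)^N\varepsilon^{-N/s}\le\frac{2^q}\Lambda,\qquad Y(0)\le2^N\lambda^N\varepsilon^{-N/s}\le2^N\lambda^{2N}.
\]

\smallskip\noindent{\it Decay of the level sets.} By Young's inequality and $\phi\le1$, we have $G(\phi-k)_+\le G^q+(\phi-k)_+$. As $Y'=-m$ a.e., \eqref{i} becomes $Y+2\sigma Y'\le2^q/\Lambda$. Integrating,
\[
m(1/8)\le16\,Y(1/16)\le16\Big(\frac{2^q}\Lambda+2^N\lambda^{2N}e^{-\sqrt\lambda/32}\Big).
\]
Thus $m(1/8)$ is as small as we wish, provided $\Lambda$ is large. In particular $m(k)\le1$ for $k\ge1/8$, and for such $k$ the right-hand side of \eqref{ii} is at most $C\,m(k)^{1-1/q}$. The Sobolev inequality in $W^{1,1}(\mathbb R^{N+1})$ and the Cauchy--Schwarz inequality now give
\[
(h-k)\,m(h)^{\frac N{N+1}}\le C\int|\nabla(\phi-k)_+|\le C\,m(k)^{1-\frac1{2q}},\qquad h>k\ge\frac18.
\]
Since $2q>N+1$, the exponent on the right is larger than the one on the left. The usual iteration along the levels $1/4-2^{-n-3}$ shows that $m(1/4)=0$ if $m(1/8)$ is small enough.
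\end{proof}

\begin{prop}[Slope estimate]\label{prop:slope}
There is $C_0=C_0(N,p,\nu)$ with the following property. Assume $\mathcal P(1,L,d)$ for some $d>0$, and set
\[
\kappa=C_0\Big(d^{1/4}+\|f\|_{L^{N,s}(Q_1)}^s\Big).
\]
If $[L,L+\kappa]\subset J$, then $u_{x_1}\le L+\kappa$ in $Q_{1/2}$.
\end{prop}

\begin{proof}
Let $\lambda_k=2^kd^{-1/2}$ and $b_k=\lambda_k|\{|f|>\lambda_k\}|^{1/N}$, for $k\ge0$. Then $\sum_kb_k^s\le C\|f\|_{L^{N,s}}^s$. Splitting $\{|f|>\lambda_k\}$ into dyadic layers and using $s/N\le1$, we get
\[
H(\lambda_k)^s\le C\sum_{j\ge k}2^{-(j-k)(N-q)s/N}\,b_j^s,\qquad\text{hence}\qquad\sum_kH(\lambda_k)^s\le C\|f\|^s_{L^{N,s}}.
\]
Define
\[
\varepsilon_k=\lambda_k^{-1/2}+\Lambda\sum_{j=0}^k2^{(j-k)/2}H(\lambda_j)^s,\qquad d_k=\frac{\varepsilon_k^2}{\lambda_k}.
\]
For $C_0$ large we have $K\sum_k\varepsilon_k\le\kappa$. Since $\kappa\le2$, we also have $\varepsilon_k\le1$ and, enlarging $C_0$, $\lambda_0\ge\Lambda$ and $\sum_k\lambda_k^{-1/2}\le1/2$. Furthermore $d_0\ge d$, and $d_{k+1}\ge d_k/4$ because $\varepsilon_{k+1}\ge\varepsilon_k/\sqrt2$. By induction, Lemma \ref{lm:step} gives
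\[
\mathcal P\Big(1-\sum_{j<k}\lambda_j^{-1/2},\ L+K\sum_{j<k}\varepsilon_j,\ d_k\Big)\qquad\text{for every }k.
\]
As $d_k\to0$, we obtain $\mathcal P(1/2,L+\kappa,0)$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

The theorem follows quickly from Proposition \ref{prop:lip} below, so we give this deduction first.

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{prop:lip} to the functions $u_n$ of Lemma \ref{lm:conv}, with $B=B_R$. Since $|f_n|\le|f|$ and $\|f\|_{L^N}\le C\|f\|_{L^{N,s}}$, the right-hand side of \eqref{lip} bounds $\limsup_n\|\nabla u_n\|_{L^\infty(B_{R/2})}$. The bound passes to the weak limit $\widetilde u$, and then to $U$ because $|\widetilde u_{x_i}-U_{x_i}|\le2\delta$.
\end{proof}

\begin{prop}[Uniform Lipschitz estimate]\label{prop:lip}
Let $\varepsilon>0$, and let $u$ be a Lipschitz weak solution of $\sum_i(g_i'(u_{x_i})+\varepsilon u_{x_i})_{x_i}=f$ in $B_R$. Then \eqref{lip} holds for $u$, with a constant depending only on $N$ and $p$.
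\end{prop}

\begin{proof}
Set $\mathcal L(r)=\max_i\|u_{x_i}\|_{L^\infty(B_r)}$. Fix $R/2\le r<\rho\le R$ and put
\[
\ell=\mathcal L(\rho),\qquad h=\frac{\rho-r}{\sqrt N},\qquad\mathcal E=h^{-\frac Np}\|\nabla u\|_{L^p(B_R)}+\|f\|_{L^{N,s}(B_R)}^{\frac1{p-1}}+\delta.
\]
We claim that $\mathcal L(r)\le\ell/2+C_1\mathcal E$ for a suitable $C_1=C_1(N,p)\ge8$. The result then follows from the standard absorption lemma \cite[Lemma 6.1]{Gi}.

We may assume $\ell>C_1\mathcal E$. For $\bar x\in B_r$, the function $v(x)=u(\bar x+hx)/(\ell h)$ is a normalized solution in $Q_1$, with
\[
A_i(t)=\tau\Big(|t|-\frac{\delta_i}\ell\Big)_+^{p-1}\frac t{|t|}+(1-\tau)\,t,\qquad\tau=\frac{\ell^{p-1}}{\ell^{p-1}+\varepsilon\ell}.
\]
Its source has $L^{N,s}$ quasi-norm at most $\ell^{1-p}\|f\|_{L^{N,s}}\le C_1^{1-p}$. Since $\delta_i/\ell\le1/8$, Lemma \ref{lm:elem} shows that \eqref{H1} and \eqref{H2} hold with $J=[1/4,1/2]$ and $\nu=\nu(p)$. Morrey's inequality and $|v_{x_i}|\le1$ give
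\[
\osc_{Q_1}v\le C\|\nabla v\|_{L^{p+N}(Q_1)}\le C\Big(\int_{Q_1}|\nabla v|^p\Big)^{\frac1{p+N}}\le C\,C_1^{-\frac p{p+N}}=:d.
\]
Thus $v$ satisfies $\mathcal P(1,1/4,d)$. For $C_1$ large we have $\kappa\le1/4$ in Proposition \ref{prop:slope}, whence $v_{x_1}\le1/2$ in $Q_{1/2}$. The same argument applies to $-v$ and to the other coordinates. As $\bar x$ is arbitrary, $\mathcal L(r)\le\ell/2$.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

\begin{proof}
We number the coordinates so that $N/s=N+\sum_{i\ge2}\theta_i$. The minimizer is built by raising the slope in the direction $e_1$ on a sequence of nested boxes.

\smallskip\noindent{\it The boxes.} Let $\mu(\lambda)=|\{|h|>\lambda\}|$ and $\varepsilon_k=(2^{k-1}\mu(2^k)^{1/N})^s$. The assumptions on $h$ give $\varepsilon_k>0$, $\varepsilon_k\to0$ and $\sum_{k\ge1}\varepsilon_k=\infty$. We consider only indices $k\ge k_0\ge1$, with $k_0$ so large that $\varepsilon_k\le1$ for all of them.

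Call $k$ {\it good} if $\varepsilon_j\le2^{(j-k)/4}\varepsilon_k$ for all $j\ge k$. For any $k$, an index $k^*$ maximizing $2^{-j/4}\varepsilon_j$ over $j\ge k$ is good, and $\varepsilon_k\le2^{-(k^*-k)/4}\varepsilon_{k^*}$. Hence the series $\sum\varepsilon_k$ still diverges when restricted to the good indices $k_1<k_2<\dots$. Set
\[
\lambda_n=2^{k_n},\qquad\tau_n=\varepsilon_{k_n},\qquad\rho_{n,1}=\frac{\tau_n}{\lambda_n},\qquad\rho_{n,i}=\frac{\tau_n^{1+\theta_i}}{\lambda_n}\quad(i\ge2),
\]
and $P_n=\prod_i(-\rho_{n,i},\rho_{n,i})$. Then $\rho_{n+1,i}\le2^{-1/2}\rho_{n,i}$ for all $i$, and
\[
|P_n|=2^N\lambda_n^{-N}\tau_n^{N/s}=\mu(\lambda_n).
\]

\smallskip\noindent{\it The function.} Take $\chi\in C^\infty_0(Q_1)$ with $\chi=1$ on $Q_{3/4}$, and let $\chi_n(x)=\chi(x_1/\rho_{n,1},\dots,x_N/\rho_{n,N})$. Note that $\chi_n=1$ on $P_{n+1}$. For a small $c\in(0,1)$, define
\[
M_1=\delta_1+2,\qquad c_n=c\,M_n^{-(p-2)_+},\qquad M_{n+1}=M_n+c_n\tau_n.
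\]
We have $M_n\le M_1+n$, and $M_n\to\infty$ because $\sum\tau_n=\infty$. For $i\ge2$, let $\zeta_i=1$ if $p<2$ and $\delta_i=0$, and $\zeta_i=0$ otherwise. The function
\[
U(x)=x_1\Big(M_1+\sum_{n\ge1}c_n\tau_n\chi_n(x)\Big)+\sum_{i\ge2}\zeta_ix_i
\]
is smooth in $\mathbb R^N\setminus\{0\}$. On $P_n\setminus P_{n+1}$ it equals $M_nx_1+c_n\tau_nx_1\chi_n+\sum_{i\ge2}\zeta_ix_i$. On this set, for $i\ge2$,
\begin{align*}
|U_{x_1}-M_n|&\le Cc,&|U_{x_1x_1}|&\le Cc_n\lambda_n,\\
|U_{x_i}-\zeta_i|&\le Cc\,\tau_n^{1-\theta_i},&|U_{x_ix_i}|&\le Cc\,\lambda_n\tau_n^{-2\theta_i}.
\end{align*}
For $c$ small, the following facts hold there:
\begin{itemize}
\item $\delta_1+1\le U_{x_1}\le2M_n$, so that $g_1''(U_{x_1})\le CM_n^{(p-2)_+}$;
\item if $i\ge2$ and $\delta_i>0$, then $|U_{x_i}|<\delta_i$, so that $g_i'(U_{x_i})=0$;
\item if $i\ge2$ and $\delta_i=0$, then $g_i''(U_{x_i})\le C\tau_n^{2\theta_i}$. For $p\ge2$ this follows from $(1-\theta_i)(p-2)=2\theta_i$, and for $p<2$ from $U_{x_i}\ge1/2$.
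\end{itemize}

\smallskip\noindent{\it The source.} Define $f=\sum_i(g_i'(U_{x_i}))_{x_i}$ away from the origin. It vanishes outside $P_1$ and, for $c$ small, $|f|\le Cc\lambda_n\le\lambda_n$ on $P_n\setminus P_{n+1}$. Given $\lambda>0$, let $n$ be the first index with $\lambda_n>\lambda$. Then
\[
|\{|f|>\lambda\}|\le|P_n|=\mu(\lambda_n)\le\mu(\lambda).
\]
In particular $f\in L^N$. We have $|\nabla U|\le Cn$ on $P_n\setminus P_{n+1}$ and $|P_n|\le2^{N-nN}$, so $U\in W^{1,r}_{loc}(\mathbb R^N)$ for every finite $r$. A cut-off argument then shows that the equation holds weakly across the origin, and $U$ is a local minimizer. Finally, $U_{x_1}=M_n$ near $\partial P_n$, so $\nabla U$ is unbounded near the origin.
\end{proof}

\section{Proof of Theorem C}\label{sec:C}

In this section $p\ge2$ and $\theta_i=1-2/p$ for all $i$. Subtracting an affine function and rescaling changes the equation, so we work with the family $\mathcal A$ of the functions
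\begin{equation}\label{family}
A^\gamma(t)=\int_0^t\big|\gamma+(1-|\gamma|)\,\tau\big|^{p-2}\,d\tau,\qquad-1\le\gamma\le1.
\end{equation}
This family is compact in $C^1([-1,1])$ and invariant under $A(t)\mapsto-A(-t)$. On $[-1,1]$, every $A\in\mathcal A$ satisfies $0\le A'\le1$, and $A'$ has at most one zero. Condition \eqref{H1} holds with $\nu=\nu(p)$, by Lemma \ref{lm:elem}.

From now on, all normalized solutions have $A_i\in\mathcal A$. An {\it entire solution} is a normalized solution in $\mathbb R^N$ with $f=0$.

\subsection{Reduction to a Liouville theorem}

\begin{lm}[Stability]\label{lm:stab}
Let $u^n$ be normalized solutions in $Q_r$, with data $A_i^n$ and $f^n$. Suppose that $A_i^n\to A_i$ in $C^1([-1,1])$, that $\|f^n\|_{L^{N,s}(Q_r)}\to0$ and that $u^n\to u$ uniformly. Then $u$ is a normalized solution with data $A_i$ and $f=0$. Moreover, for every $i$,
\[
\limsup_{n\to\infty}\,\sup_{Q_{r/2}}u^n_{x_i}\le\sup_{Q_r}u_{x_i},\qquad\liminf_{n\to\infty}\,\inf_{Q_{r/2}}u^n_{x_i}\ge\inf_{Q_r}u_{x_i}.
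\]
\end{lm}

\begin{proof}
Test the equation of $u^n$ with $\chi(u^n-u)$, where $\chi\ge0$ is a cut-off function. Since $\nabla u^n\to\nabla u$ weakly$^*$ in $L^\infty$, we get
\[
\sum_i\int\chi\,\big(A_i^n(u^n_{x_i})-A_i^n(u_{x_i})\big)(u^n_{x_i}-u_{x_i})\to0.
\]
By \eqref{H1}, $\nabla u^n\to\nabla u$ in $L^p_{loc}$, and the equation passes to the limit.

By scaling and symmetry, it remains to prove the first inequality for $r=1$ and $i=1$. We may assume $L:=\sup u_{x_1}<1$. Choose an interval $J=[L',L'']$ with $L<L'<L''<1$, arbitrarily close to $L$, on which $A_1'>0$. By Lemma \ref{lm:elem}, the $A_1^n$ satisfy \eqref{H2} for large $n$, with $\nu$ independent of $n$. Also, $u^n$ satisfies $\mathcal P(1,L',d_n)$ with $d_n\to0$. Proposition \ref{prop:slope} gives $u^n_{x_1}\le L''$ in $Q_{1/2}$ for large $n$.
\end{proof}

\begin{prop}[Liouville theorem]\label{prop:liou}
In every dimension, entire solutions are affine.
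\end{prop}

Taking this for granted for the moment, we derive Theorem C.

\begin{proof}[Proof of Theorem C]
{\it Decay of the oscillation.} We claim that for every $\eta>0$ there is $r=r(N,p,\eta)\in(0,1)$ such that every normalized solution in $Q_1$ satisfies
\begin{equation}\label{decay}
\|f\|_{L^{N,s}(Q_1)}\le r\qquad\Longrightarrow\qquad\max_i\,\osc_{Q_r}u_{x_i}\le\eta.
\end{equation}
Otherwise, let $u^n$ be a counterexample with $r=1/n$. Along a subsequence, the functions $n\,(u^n(x/n)-u^n(0))$ converge locally uniformly to an entire solution, which is affine. By Lemma \ref{lm:stab}, their gradients converge to a constant uniformly in $Q_1$. This is a contradiction.

\smallskip\noindent{\it Continuity.} By Theorem A, on each $\Omega'\Subset\Omega$ the function $U/\ell$ is a normalized solution if $\ell$ is large. Here $A_i=A^0$ and the source is $f/((p-1)\ell^{p-1})$. By dominated convergence, the $L^{N,s}$ quasi-norm of $f$ on a cube tends to $0$ as the cube shrinks to a point. Thus \eqref{decay} shows that the oscillation of $\nabla U$ vanishes at every point, and $U\in C^1(\Omega)$.

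\smallskip\noindent{\it H\"older continuity.} Let $f\in L^q_{loc}$ with $q>N$. Fix $\eta=2^{(1-p)/2}$ and the corresponding $r$. Choose $\sigma>0$ such that $\|g\|_{L^q(Q_1)}\le\sigma$ implies $\|g\|_{L^{N,s}(Q_1)}\le r$. Choose $0<h\le\eta r$ with $h^{1-N/q}\le1/2$. After rescaling and dividing by a large constant, it is enough to consider a normalized solution $u$ in $Q_1$ with $A_i=A^0$ and $\|f\|_{L^q(Q_1)}\le\sigma$.

We prove by induction that for every $k\ge0$ there are $\zeta_i\in\mathbb R$ and $\omega_i>0$ such that, for all $i$,
\begin{equation}\label{induction}
\omega_i^2(|\zeta_i|+\omega_i)^{p-2}=2^{-k},\qquad|u_{x_i}-\zeta_i|\le\omega_i\quad\text{in }\prod_{j=1}^N\Big(-\frac{h^k}{\omega_j},\frac{h^k}{\omega_j}\Big)\subset Q_1.
\end{equation}
For $k=0$ take $\zeta_i=0$ and $\omega_i=1$. Assume \eqref{induction}, and note that $\omega_i\le2^{-k/p}\le1$. Set
\[
v(y)=h^{-k}\big(u(x)-\langle\zeta,x\rangle\big),\qquad x_i=h^ky_i/\omega_i.
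\]
With $\gamma_i=\zeta_i/(|\zeta_i|+\omega_i)$, we have
\[
A^0(\zeta_i+\omega_it)=A^0(\zeta_i)+\omega_i(|\zeta_i|+\omega_i)^{p-2}A^{\gamma_i}(t).
\]
Hence $v$ is a normalized solution in $Q_1$, with $A_i=A^{\gamma_i}$ and source $2^kh^kf(x(y))$. The $L^q(Q_1)$ norm of this source is at most $2^kh^{k(1-N/q)}\sigma\le\sigma$.

By \eqref{decay}, there are $\zeta_i'$ with $|\zeta_i'-\zeta_i|\le\omega_i$ such that $|u_{x_i}-\zeta_i'|\le\eta\,\omega_i$ on the image of $Q_r$. Define $\omega_i'>0$ by $(\omega_i')^2(|\zeta_i'|+\omega_i')^{p-2}=2^{-k-1}$. Since
\[
(\eta\omega_i)^2(|\zeta_i'|+\eta\omega_i)^{p-2}\le\eta^2\,2^{p-2}\,2^{-k}=2^{-k-1},
\]
we have $\omega_i'\ge\eta\omega_i$. Therefore $h^{k+1}/\omega_i'\le r\,h^k/\omega_i$, and \eqref{induction} holds for $k+1$.

The box in \eqref{induction} contains $Q_{h^k}$, so $\osc_{Q_{h^k}}u_{x_i}\le2^{1-k/p}$ for all $k$. This proves the theorem with $\alpha=\log2/(p\log(1/h))$.
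\end{proof}

\subsection{Two maximum principles}
The first one is a boundary point lemma for the doubled problem, at $t=0$.

\begin{lm}\label{lm:hopf}
Let $V$ be an entire solution, and let $M\in(-1,1]$ satisfy $A_1'(M)>0$. If
\[
V(x+te_1)-V(x)<Mt\qquad\text{for all }x\in\mathbb R^N,\ t>0,
\]
then $\sup_{Q_r}V_{x_1}<M$ for some $r>0$.
\end{lm}

\begin{proof}
By Lemma \ref{lm:elem}, conditions \eqref{H1} and \eqref{H2} hold with some $\nu$ and $J=[M-\varepsilon_0,M]$, where $0<\varepsilon_0\le1$. Let $T\in(0,1)$, to be chosen depending only on $N$ and $\nu$. By compactness, there is $\varepsilon\in(0,\varepsilon_0]$ such that $V(y+Te_1)-V(y)\le MT-\varepsilon$ for $y\in Q_1$. For $\mu\ge1$ set
\[
\beta(t)=\frac\varepsilon\mu\,e^{-\mu T}\sinh(\mu t),\qquad\omega(t)=Mt-\beta(t).
\]
On $[0,T]$ we have $\omega'\in J$, $\omega''=-\mu^2\beta$ and $\varepsilon e^{-\mu T}t\le\beta\le\varepsilon$.

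We use the notation of Lemma \ref{lm:double}, with $u=V$ and $R=1$. The function $v=\Phi_+$ satisfies $v\le\beta(t)$, and vanishes for $t=0$ and $t=T$. We extend it by zero to the cube $\mathcal Q=(-1,1)^{N+1}$. Its Lipschitz constant depends only on $N$.

Since the $A_i$ are $1$-Lipschitz, $|\mathcal B|^2\le\langle\mathcal B,\nabla\Phi\rangle$. Hence $\langle\mathcal B,\nabla(\chi^2v)\rangle\ge-|\nabla\chi|^2v^2$. For any Lipschitz $\chi$ vanishing on $\partial\mathcal Q$, inequality \eqref{double} thus gives
\[
2\nu\mu^2\int\chi^2v^2\le2\nu\mu^2\int\beta\,\chi^2v\le\int|\nabla\chi|^2v^2.
\]
Take $\chi=\exp\big(\mu\sqrt{\nu/2}\,\operatorname{dist}(X,\partial\mathcal Q)\big)-1$. Then $|\nabla\chi|^2\le\nu\mu^2(\chi^2+1)$, and so $\int\chi^2v^2\le\int v^2\le2^{N+1}$. The $L^2$ norm of $v$ on $\frac12\mathcal Q$ is therefore exponentially small in $\mu$. As $v$ is Lipschitz, we have $\sup_{\frac12\mathcal Q}v^{N+3}\le C\int_{\frac12\mathcal Q}v^2$. Consequently
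\[
v\le Ce^{-c\mu}\quad\text{in }\tfrac12\mathcal Q,
\]
with $C,c>0$ depending only on $N$ and $\nu$.

It follows that $V$ satisfies $\mathcal P(T/2,\,M-\varepsilon e^{-\mu T},\,Ce^{-c\mu})$. We rescale $Q_{T/2}$ to $Q_1$ and apply Proposition \ref{prop:slope}, in which $\kappa=C_0(2C/T)^{1/4}e^{-c\mu/4}$. Fix $T<c/4$. For $\mu$ large we have $\kappa<\varepsilon e^{-\mu T}$, so the proposition does apply. It gives $V_{x_1}\le M-\varepsilon e^{-\mu T}+\kappa<M$ in $Q_{T/4}$.
\end{proof}

The second one propagates the contact of two solutions along $e_1$. We say that $\nabla V$ is {\it continuous at $\bar x$} if its essential oscillation on $B_r(\bar x)$ tends to $0$ with $r$. In that case $V$ is differentiable at $\bar x$.

\begin{lm}\label{lm:bony}
Let $V\le V^*$ be entire solutions of the same equation, and let $Z=\{V=V^*\}$. Assume one of the following:
\begin{enumerate}
\item[(a)] $V^*$ is affine and $A_1'(V^*_{x_1})>0$;
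\item[(b)] at every $\bar x\in Z$, both $\nabla V$ and $\nabla V^*$ are continuous, and $A_1'(V_{x_1}(\bar x))>0$.
\end{enumerate}
Then $Z+\mathbb Re_1=Z$.
\end{lm}

\begin{proof}
Suppose not. After a translation, $0\notin Z$ and $\pm he_1\in Z$ for some $h>0$ and some choice of sign. Write $x=(x_1,x')$, and minimize $\pm x_1+K|x'|^2$ over $Z\cap\{\pm x_1\ge0\}$. A minimum point satisfies $|x'|^2\le h/K$. Since $Z$ is closed, for $K$ large this point does not lie on $\{x_1=0\}$. It is thus a local minimum point on $Z$. Moving the origin to it, we find $r>0$ and a vector $\mathbf n$ with $|n_1|=1$ such that
\begin{equation}\label{exterior}
0\in Z,\qquad Z\cap\overline{B_r}\subset\{x:\langle\mathbf n,x\rangle\ge-K|x|^2\}.
\end{equation}

\smallskip\noindent{\it Case} (a). The function $\psi=\langle\mathbf n,x\rangle+(K+1)|x|^2$ is positive on $Z\cap\partial B_r$. Reducing $r$, we may assume $|\psi_{x_1}|\ge1/2$ in $B_r$. Let $\Psi=V^*+\varepsilon(1-e^{-\mu\psi})$, and let the $A_i$ be defined on all of $\mathbb R$ by \eqref{family}. Taking first $\mu$ large and then $\varepsilon>0$ small, we have
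\[
\sum_i\big(A_i(\Psi_{x_i})\big)_{x_i}=\varepsilon\mu e^{-\mu\psi}\sum_iA_i'(\Psi_{x_i})\big(2K+2-\mu\psi_{x_i}^2\big)\le0\quad\text{in }B_r.
\]
For $\varepsilon$ small we also have $\Psi>V$ on $\partial B_r$. Indeed, $\Psi>V^*$ where $\psi>0$, while $V^*-V$ has a positive lower bound on $\partial B_r\cap\{\psi\le0\}$. Let $c=\min_{\partial B_r}(\Psi-V)>0$. Testing with $(V-\Psi+c)_+$ gives $\Psi\ge V+c$ in $B_r$, since the $A_i$ are strictly increasing. This contradicts $\Psi(0)=V(0)$.

\smallskip\noindent{\it Case} (b). The Lipschitz function $W=V^*-V\ge0$ solves
\[
\sum_i(a_iW_{x_i})_{x_i}=0,\qquad a_i=\int_0^1A_i'(V_{x_i}+\tau W_{x_i})\,d\tau\in[0,1].
\]
As $\nabla W(0)=0$, each $a_i$ has the essential limit $\bar a_i=A_i'(V_{x_i}(0))$ at the origin, and $\bar a_1>0$. Write $|\xi|_a^2=\sum_ia_i\xi_i^2$, and similarly for $\bar a$. Let $b=|\mathbf n|_{\bar a}>0$ and $\vartheta=2N/(2N+1)$. Fix $\eta\in(0,1)$ so small that
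\[
4c:=(1-\eta)\,b-\vartheta\,(b+\eta|\mathbf n|)>0,
\]
and put $T=c/16$. By \eqref{exterior}, after a dilation we may assume that
\begin{gather*}
(1-\eta)|\xi|_{\bar a}\le|\xi|_a\le|\xi|_{\bar a}+\eta|\xi|\quad\text{a.e.\ in }B_1,\text{ for all }\xi,\\
W>0\quad\text{on }\overline{B_1}\cap\{\langle\mathbf n,x\rangle\le-T\}.
\end{gather*}

Let $\tau>0$ and $Y=(W+\tau)^{-N}$, and denote by $\|\cdot\|$ the $L^2$ norm. Let $\chi$ be Lipschitz and supported in $\overline{B_1}$. Testing the equation with $\chi^2(W+\tau)^{-2N-1}$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{moser}
\big\||\chi\nabla Y|_a\big\|\le\vartheta\,\big\||Y\nabla\chi|_a\big\|.
\end{equation}
For $\mu\ge1$ take $\chi=e^{-\mu\langle\mathbf n,x\rangle}\chi_0$, with $\chi_0\ge0$, and set $v=e^{-\mu\langle\mathbf n,x\rangle}Y$. Then
\[
\chi\nabla Y=\nabla(\chi_0v)+\mu\chi_0v\,\mathbf n-v\nabla\chi_0,\qquad Y\nabla\chi=v\nabla\chi_0-\mu\chi_0v\,\mathbf n.
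\]
Since $\int\chi_0v\,(\chi_0v)_{x_i}=0$ and the $\bar a_i$ are constants,
\[
\big\||\nabla(\chi_0v)+\mu\chi_0v\,\mathbf n|_{\bar a}\big\|\ge\mu b\,\|\chi_0v\|.
\]
Thus \eqref{moser} implies
\[
(1-\eta)\big(\mu b\|\chi_0v\|-\|v\nabla\chi_0\|\big)\le\vartheta\big(\mu(b+\eta|\mathbf n|)\|\chi_0v\|+\|v\nabla\chi_0\|\big),
\]
and hence $2c\mu\|\chi_0v\|\le\|v\nabla\chi_0\|$.

Fix a Lipschitz function $\chi_1\ge0$, supported in $\overline{B_1}\cap\{\langle\mathbf n,x\rangle\ge-2T\}$ and equal to $1$ on $B_{1/2}\cap\{\langle\mathbf n,x\rangle>-T\}$. The choice $\chi_0=e^{-c\mu|x|}\chi_1$ gives
\begin{equation}\label{agmon}
c\mu\,\|\chi_0v\|\le\|e^{-c\mu|x|}\,v\,\nabla\chi_1\|.
\end{equation}
We now take $\tau=e^{-c\mu/(2N)}$. Below, $C$ denotes constants independent of $\mu$. Where $\nabla\chi_1\ne0$, either $\langle\mathbf n,x\rangle\le-T$, and then $Y\le C$, or $|x|\ge1/2$, and then $e^{-c\mu|x|}Y\le1$. So the right-hand side of \eqref{agmon} is at most $Ce^{2\mu T}=Ce^{c\mu/8}$.

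On the other hand, $W\le C\tau$ in $B_\tau$, because $W(0)=0$. Since $\mu\tau\to0$, for large $\mu$ we get $\chi_0v\ge\tau^{-N}/C$ in $B_\tau$. Hence $\|\chi_0v\|\ge\tau^{-N/2}/C=e^{c\mu/4}/C$. Letting $\mu\to\infty$ in \eqref{agmon}, we reach a contradiction.
\end{proof}

\subsection{Proof of the Liouville theorem}

\begin{proof}[Proof of Proposition \ref{prop:liou}]
We use induction on $N$. For $N=1$ the claim holds because $A_1$ is strictly increasing. Let $N\ge2$, and let $u$ be an entire solution which is not affine, say with $u_{x_1}$ not constant. The function $A_1'$ cannot vanish at both $\sup u_{x_1}$ and $\inf u_{x_1}$. Replacing $u$ by $-u$ if needed, we may assume that $M=\sup u_{x_1}>-1$ satisfies $A_1'(M)>0$.

Let $\mathcal S$ be the set of entire solutions $V$ of the same equation with $V_{x_1}\le M$. It is closed under translations, rescalings, locally uniform limits and the map $V(x)\mapsto-V(-x)$. A nontrivial closed segment, half-line or line parallel to $e_1$ is called {\it extremal} for $V$ if $V-Mx_1$ is constant on it.

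\smallskip\noindent{\it Step 1: if $V\in\mathcal S$ has an extremal half-line, then $V$ is affine and $V_{x_1}=M$.}
We may assume $V(te_1)=Mt$ for $t\le0$. The function $V(x_1,x')-Mx_1$ is nonincreasing in $x_1$, and is bounded by $C|x'|$ for $x_1\le0$. As $x_1\to-\infty$, it converges locally uniformly to a function $v^-(x')$ with $v^-(0)=0$. Being a limit of translates of $V$, the function $V^*=Mx_1+v^-(x')$ is an entire solution. Hence $v^-$ is an entire solution in dimension $N-1$, and is affine by the inductive hypothesis.

We have $V\le V^*$, with equality at the origin. By Lemma \ref{lm:bony}(a), equality holds on the whole $x_1$-axis. The limit $v^+(x')$ of $V-Mx_1$ as $x_1\to+\infty$ is then finite, and it is affine for the same reason as $v^-$. Since $v^+\le v^-$ and $v^+(0)=v^-(0)$, the two affine functions coincide. By monotonicity, $V=V^*$.

\smallskip\noindent{\it Step 2: the same is true if $V\in\mathcal S$ has an extremal segment.}
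Let $\bar x$ be any point of any extremal segment, possibly an endpoint. Along a sequence $\rho\to0$, the functions $(V(\bar x+\rho x)-V(\bar x))/\rho$ converge to an element of $\mathcal S$ with an extremal half-line. This limit is affine by Step 1, with slope $M$ in the direction $e_1$. By Lemma \ref{lm:stab}, $\nabla V$ is continuous at $\bar x$ and $V_{x_1}(\bar x)=M$.

Now let $h>0$ be the length of an extremal segment, and set $V^*(x)=V(x-he_1)+Mh$. Then $V\le V^*$, and the contact set $Z$ consists of the points $x$ for which $[x-he_1,x]$ is extremal. So $Z$ is not empty and, by the previous paragraph, assumption (b) of Lemma \ref{lm:bony} holds. Therefore $Z$ contains a line parallel to $e_1$. This line is extremal, and Step 1 applies.

\smallskip\noindent{\it Step 3: conclusion.}
Along a sequence $R\to\infty$, the functions $(u(Rx)-u(0))/R$ converge locally uniformly to some $V\in\mathcal S$. Suppose that $V$ has no extremal segment. Then Lemmas \ref{lm:hopf} and \ref{lm:stab} give, for some $r>0$,
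\[
\limsup_{R\to\infty}\,\sup_{Q_{rR/2}}u_{x_1}<M,
\]
against the definition of $M$. Hence $V$ has an extremal segment, and $V_{x_1}\equiv M$ by Step 2. Lemma \ref{lm:stab} now gives $\liminf_R\inf_{Q_R}u_{x_1}\ge M$. Thus $u_{x_1}\equiv M$, contrary to our assumption.
\end{proof}

\appendix
\section{The structure conditions}

\begin{lm}\label{lm:elem}
{\rm(i)} Let $A_1$ be nondecreasing on $[-1,1]$, and let $0<c,\varrho\le1$. If $A_1'\ge c$ at the points of $[-1,1]$ within distance $\varrho$ from $J$, then \eqref{H2} holds with $\nu=c\varrho/2$.

{\rm(ii)} Let $\theta_i=(1-2/p)_+$. Then \eqref{H1} holds, with $\nu=\nu(p)$, for every convex combination of $t$ and $|t|^{p-2}t$. If $p\ge2$, it also holds for every function $A^\gamma$ in \eqref{family}.
\end{lm}

\begin{proof}
For (i), observe that $|A_1(a)-A_1(b)|\ge c\min\{|a-b|,\varrho\}$ and $|a-b|\le2$.

For (ii) with $p<2$, both functions have derivative at least $p-1$ on $[-1,1]$. For $p\ge2$ it suffices to consider $A^\gamma$, since $t=A^1(t)$ and $|t|^{p-2}t=(p-1)A^0(t)$. If $|\gamma|\ge2/3$, then $(A^\gamma)'\ge3^{2-p}$ on $[-1,1]$. Otherwise $(A^\gamma)'(t)\ge3^{2-p}|t-t_0|^{p-2}$ for some $t_0\in\mathbb R$. In both cases $A^\gamma(a)-A^\gamma(b)\ge c(p)(a-b)^{p-1}$ for $-1\le b<a\le1$.
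\end{proof}

\end{document}
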